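\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\def\proof{\noindent{\bf Proof:}\quad}
\def\qed{\hfill$\square$\medskip}
\def\cG{{\cal G}}
\def\cT{{\cal T}}
\def\e{\epsilon}
\def\s{\sigma}

\begin{document}

\title{Asymptotic enumeration of minor-closed classes\\ of graphs of bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every minor-closed class of graphs that contains the planar graphs and has bounded genus has asymptotically $c\,n^\alpha(\log n)^\beta\gamma^n n!$ labelled members with $n$ vertices, where $\gamma$ is the planar growth constant. The exponents are read off from the pinched surfaces that the class contains, and $4\alpha$ and $\beta$ are integers. Minors may be required as well as forbidden. This gives asymptotic formulas for graphs with given orientable and nonorientable genus, and for the probability that a random graph on a surface avoids a given nonplanar minor.
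\end{abstract}

\section{Introduction}

Gim\'enez and Noy~\cite{GN} showed that there are asymptotically $c\,n^{-7/2}\gamma^nn!$ labelled planar graphs, with $\gamma\doteq27.23$. McDiarmid~\cite{McD} found that $\gamma$ is the growth constant on every surface. The exponent of $n$ was then determined by Bender and Gao~\cite{BG} for orientable surfaces and by Chapuy, Fusy, Gim\'enez, Mohar and Noy~\cite{CFGMN} for all surfaces: it is $5h/4-7/2$ in Euler genus $h$.

The graphs on a surface form a minor-closed class, and one would like such a formula for minor-closed classes in general. Formulas are known for classes specified by suitable 3-connected components~\cite{GNR} and for a number of examples with small excluded minors~\cite{BW}. Those proofs start from equations for the generating function, which a list of excluded minors seldom provides. In this paper we treat every minor-closed class lying between the planar graphs and the graphs on some surface, with no knowledge of its excluded minors. A typical member turns out to consist of a few large graphs on surfaces, joined at a bounded number of vertices, and the exponents record the best way of doing this.

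Graphs are simple, and the graphs we count have vertex set $[n]$. The genus of a surface or graph is its Euler genus unless stated otherwise.

\begin{defn}[Tame Classes]
A class $\cG$ of graphs is {\em tame} if
\begin{itemize}
\item its members have bounded genus;
\item for some $L_0$, membership of $G$ depends only on which graphs with at most $L_0$ vertices are minors of $G$;
\item for some graph $G_0$, the disjoint union of $G_0$ with any planar graph is in $\cG$.
\end{itemize}
\end{defn}
A minor-closed class has finitely many excluded minors~\cite{RS20}. So it is tame if it has bounded genus and contains the planar graphs.

\begin{defn}[Shapes]
A {\em shape} $\s$ is a closed connected surface $\Sigma$ of genus $h$, with $m\ge0$ open discs ({\em holes}) removed, and with a finite nonempty set of points ({\em terminals}) on the boundary of each hole. The holes have disjoint closures.
\begin{itemize}
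\item The {\em weight} of $\s$ is $e(\s)=5h/4+m-5/2$.
\item A {\em $\s$-graph} is a graph that has the terminals among its vertices and can be drawn in $\s$ with the terminals in their places, meeting the boundary nowhere else.
\item A {\em rooted minor} of a graph with terminals is a minor in which no terminal is deleted and no two terminals are merged.
\end{itemize}
\end{defn}
The weight is negative for the sphere with at most two holes and the projective plane with at most one. It is zero only for the torus and Klein bottle without holes.

\begin{defn}[Schemes]
A {\em scheme} consists of shapes $\s_1,\dots,\s_s$ of nonnegative weight, a finite graph $J$ (the {\em frame}) with three distinct {\em roots}, and a map $\varphi$ from the set of all terminals to $V(J)$.
\begin{itemize}
\item A {\em gluing} is obtained from $J$ and $\s_i$-graphs $P_i$ by identifying each terminal $t$ with $\varphi(t)$ and discarding loops and repeated edges.
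\item The {\em order} of the scheme is $(E,b)$, where $E$ is the sum of the positive weights and $b$ is the number of zero weights. Orders are compared lexicographically.
\item Given a hole, let $C$ be the union of the components of $J$ that contain images of its terminals. The hole is {\em removable} if $C$ contains no root and no image of a terminal of another hole, and $C$ together with pendant edges $t\varphi(t)$ can be drawn in a disc with the terminals $t$ of the hole on the boundary in their cyclic order. The scheme is {\em reduced} if no hole is removable.
\item The scheme {\em belongs to} $\cG$ if there are $\s_i$-graphs $H_i$ such that the gluing is in $\cG$ whenever each $P_i$ has $H_i$ as a rooted minor. For minor-closed $\cG$ this says that all gluings are in $\cG$.
\end{itemize}
\end{defn}

\begin{thm}[Tame Classes]\label{T1}
Let $\cG$ be tame. The reduced schemes belonging to $\cG$ have a largest order $(E,b)$, with $E\ge1/2$. The number of graphs in $\cG$ with vertex set $[n]$ is asymptotic to
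$$c\,n^{E-4}(\log n)^b\,\gamma^n\,n!$$
for some constant $c>0$.
\end{thm}

\begin{thm}[Some Exponents]\label{T2}
In each formula, $c$ is a positive constant.
\begin{itemize}
\item[(i)] {\bf(avoiding a minor)} Let $H$ be a nonplanar graph embeddable in $\Sigma$. A uniformly random graph on $[n]$ embeddable in $\Sigma$ has no $H$ minor with probability asymptotic to $c\,n^{-a}(\log n)^b$, where $4a$ is a positive integer and $b$ is a nonnegative integer.
\item[(ii)] {\bf(large face-width)} If moreover $H$ is 3-connected and has an embedding in $\Sigma$ of sufficiently large face-width, then $b=0$. In this case $a=1/2$ if $\Sigma$ is orientable and $a=1/4$ if it is not.
\item[(iii)] {\bf(both genera)} The graphs with given orientable genus and given nonorientable genus, if there are any, are counted by a formula as in Theorem~\ref{T1}.
\item[(iv)] {\bf(two examples)} Asymptotically $c\,n^{-3/2}\gamma^nn!$ graphs embed in both the torus and the Klein bottle, and $c\,n^{-1}(\log n)^{k-1}\gamma^nn!$ graphs are disjoint unions of $k$ toroidal graphs.
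\end{itemize}
\end{thm}

\noindent{\bf Remark (The Roots)}. The three roots are a device which makes the largest part of the graph have positive weight. For the graphs on $\Sigma$, the best scheme is $\Sigma$ with one hole for each root, and $E-4=5h/4-7/2$. The formulas of~\cite{GN,BG,CFGMN} are an input to our proof, and we do not reprove them.

\smallskip\noindent{\bf Remark (Face-Width)}. Bender and Gao~\cite{BG} observe that their relative errors, including the one from discarding small face-width, are $O(n^{-1/2})$. They predict $O(n^{-1/4})$ for nonorientable surfaces. Theorem~\ref{T2}(ii) shows that the graphs of small face-width really are this common.

\medskip
The sections are arranged as follows.
\begin{description}
\item[Section~\ref{S2}:] We collect estimates for cutting surfaces, a technique taken from~\cite{BG,CFGMN}, and the tools we need from graph minor theory.
\item[Section~\ref{S3}:] We show that the local statistics of 3-connected maps are exponentially concentrated on every surface.
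\item[Section~\ref{S4}:] We deduce local convergence for connected graphs. For the sphere, local convergence is due to Stufler~\cite{St}. We then show that the minors rooted near random vertices also converge.
\item[Sections~\ref{S5} and~\ref{S6}:] We count the graphs to be glued, and then the distinct graphs obtained by gluing them.
\item[Sections~\ref{S7} and~\ref{S8}:] We prove the two theorems.
\item[Section~\ref{S9}:] We comment on what the method leaves open.
\end{description}

\section{Some Technical Lemmas}\label{S2}

Let $c_\Sigma(n)$ count the connected graphs on $[n]$ embeddable in $\Sigma$. By~\cite{GN,BG,CFGMN},
\begin{equation}\label{known}
c_\Sigma(n)\sim c\,n^{5h/4-7/2}\gamma^nn!,
\end{equation}
and the same holds, with another constant, without connectivity.

The {\em capped} version of a $\s$-graph has one new vertex for each hole, joined to the terminals of that hole. It embeds in $\Sigma$.

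\begin{lemma}\label{count}
The number of $\s$-graphs whose set of nonterminals is $[n]$ is $O\bigl((n+1)^{e(\s)-1}\gamma^nn!\bigr)$.
\end{lemma}
\proof Suppose there are $k$ terminals. The capped graphs have $n+k+m$ named vertices, and the neighbours of the caps are prescribed. By symmetry they form a fraction $O((n+1)^{-k})$ of the graphs embeddable in $\Sigma$. Now use (\ref{known}). \qed

We use the following standard facts about the convolution $f$ of nonnegative sequences $f_i(j)=O((j+1)^{e_i-1})$, where $4e_i\in\mathbb Z$. Define $(E,b)$ from the $e_i$ as for a scheme.
\begin{itemize}
\item[(C1)] If $E>0$, then $f(n)=O(n^{E-1}\log^bn)$. The terms in which the indices with $e_i<0$ total at least $N$ contribute $O(N^{-1/4}n^{E-1}\log^bn)$.
\item[(C2)] If $E=0$, then $f(n)=O(n^{-1}\log^{b-1}n)$ for $b>0$, and $f(n)=O(n^{\max e_i-1})$ for $b=0$.
\item[(C3)] If $E>0$, all $e_i\ge0$ and $f_i(j)\sim c_ij^{e_i-1}$ with $c_i>0$, then $f(n)\sim c\,n^{E-1}\log^bn$. Choose a term with probability proportional to its value. With probability close to 1, the indices with $e_i>0$ exceed $\delta n$ for small $\delta$. The others tend to infinity and are $o(n)$, in probability.
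\end{itemize}

\begin{defn}[Curve Systems]
A {\em curve system} for a graph $P$ drawn in a shape is a connected graph $\Gamma$, drawn in the same shape, that meets $P$ only in common vertices. Its {\em size} is its number of edges. It is {\em trivial} if it lies in a disc of $\Sigma$ that contains at most one hole and is disjoint from the others.
\end{defn}
{\em Cutting} along $\Gamma$ splits each vertex on $\Gamma$ into one copy for each sector, and these copies become terminals. Any hole left without terminals is filled in. The total genus does not increase. Before any filling, a cut along a simple closed curve in the interior lowers the total weight by $1/2$ if the curve is two-sided and by $1/4$ if it is one-sided.

\begin{lemma}\label{cut}
Cut a shape $\s$ with $e(\s)\ge0$ along a nontrivial $\Gamma$. Then either all the resulting shapes have negative weight, or the nonnegative weights have sum less than $e(\s)$.
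\end{lemma}
\proof Filling holes only lowers weights, so we may ignore it. Let $S_1,\dots,S_p$ be the resulting surfaces of nonnegative weight, with $p\ge1$. Shrink them slightly away from their boundaries. What remains of $\s$ consists of collars of holes and a connected surface $U$ containing $\Gamma$. Suppose $U$ shares $u\ge1$ curves with the $S_i$. Then
$$e(\s)=\sum e(S_i)+e(U)+u/2.$$
We have $e(U)+u/2>0$ unless $U$ is a disc, or an annulus with $u=1$. In those two cases $\Gamma$ is trivial. \qed

The {\em face-width} of an embedding is the least number of times that a noncontractible curve meets the graph.

\begin{lemma}\label{fw}
Fix $k$ and $\Sigma$ with $h\ge1$. Among the graphs embeddable in $\Sigma$, the fraction having some embedding of face-width at most $k$ is $O(n^{-1/2})$ if $\Sigma$ is orientable, and $O(n^{-1/4})$ otherwise.
\end{lemma}
\proof Cut along a simple noncontractible curve that meets the graph only in vertices, at least one and at most $k+1$ of them. Put $e=5h/4-5/2$. We obtain either one shape, of weight $e-1/2$ or $e-1/4$, or two shapes with weights summing to $e-1/2$. In the second case both weights are nonzero and at least $-1/4$. If $\Sigma$ is orientable, the curve is two-sided and the two weights are positive. Apply Lemma~\ref{count}, (C1) and (C2). \qed

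We quote two theorems on embeddings. The first is due to Robertson and Seymour~\cite[Sections 6 and 9]{RS7}; see also~\cite[(3.2)]{RS12}. In their language, (W) excludes short schisms and (L) says that $P$ is boundary-linked.

\begin{lemma}\label{RS}
Let $\s$ be a shape other than a sphere with at most two holes. Here we also allow holes without terminals. For every $\s$-graph $H$ there is a $w$ such that $H$ is a rooted minor of every graph $P$ drawn in $\s$ that satisfies the following.
\begin{itemize}
\item[(W)] Every curve system of size at most $w$ is trivial.
\item[(L)] Let a simple closed curve in $\s$ meet $P$ only in vertices and bound a disc of $\Sigma$ containing exactly one hole. Then it passes through at least as many vertices as that hole has terminals.
\end{itemize}
\end{lemma}

The second concerns uniqueness~\cite{RV,Mo}. For each $\Sigma$ there is a $w_\Sigma\ge3$ such that a 3-connected graph with an embedding in $\Sigma$ of face-width at least $w_\Sigma$ has no other embedding in any surface of genus at most $h$. For the sphere there is no condition on face-width, and this is Whitney's theorem.

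\begin{lemma}\label{rigid}
Each shape $\s$ has a connected $\s$-graph $H_\s$ of genus $h$ with the following property. Glue a graph $C$ to $H_\s$ along the terminals of some of the holes, and suppose the result has genus at most $h$. Then no component of $C$ meets two holes, and each of these holes satisfies the disc condition in the definition of a removable hole.
\end{lemma}
\proof Take a 3-connected map in $\Sigma$ of face-width at least $w_\Sigma$ with one special face for each hole. Attach the terminals in order, by pendant edges, to distinct vertices ({\em feet}) of the special faces. Choose the map so fine that no other face contains two feet.

An embedding of the glued graph in genus at most $h$ restricts to this map, by uniqueness. So each component of $C$, with its pendant edges, lies in a face. If it has two or more feet, that face is special. If it has one foot, it is planar and can be moved into the special face. \qed

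\begin{defn}[Folios and Pieces]
The {\em $L$-folio} of a graph with terminals is the set of its rooted minors with at most $L$ nonterminals. It is {\em full} for $\s$ if it consists of exactly the $\s$-graphs with at most $L$ nonterminals.

For each $\s$ with $e(\s)\ge0$, fix $L_\s$ larger than $L_0$, than $|V(H_\s)|$, and than the number of vertices of every excluded minor for $\Sigma$. A {\em $\s$-piece} is a connected graph with the terminals of $\s$ whose $L_\s$-folio is full.
\end{defn}
Folios were introduced in~\cite{RS13}. Their basic property is this.
\begin{itemize}
\item[(F)] Suppose a graph is formed from several graphs by identifying terminals, and some of the resulting vertices are kept as terminals. Then its $L$-folio is determined by the $L$-folios of the parts.
\end{itemize}
To see this, restrict the branch sets of a minor to one part, and split them so that each terminal lies in a set of its own. At most $L$ of the sets contain no terminal.

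By superimposing drawings we obtain a connected $\s$-graph $H_\s^+$ whose $L_\s$-folio is full. Comparing with it and using (F), we see that every capped $\s$-piece embeds in $\Sigma$. We also see that, for a given scheme, all gluings of pieces are in $\cG$ if the scheme belongs to $\cG$, and none are otherwise.

\section{Counting Quadrangulations by Their Balls}\label{S3}

\begin{defn}[Cores and Decorations]
A {\em core} is a 3-connected map in $\Sigma$, of face-width at least $w_\Sigma$ if $h\ge1$.
\begin{itemize}
\item A {\em vertex decoration} is a connected planar graph with a root vertex.
\item An {\em edge decoration} is a planar network, in the sense of~\cite{BG}, with a vertex decoration attached at every vertex other than the two poles.
\item A decoration with $j$ labelled vertices has {\em mass} $\gamma^{-j}/j!$. Roots are labelled and poles are not. The total masses of the two kinds of decoration are $\xi$ and $\eta$.
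\item A core with $v$ vertices and $\ell$ edges has mass $\xi^v\eta^\ell$.
\end{itemize}
\end{defn}
Replacing all vertices and edges of a core by decorations gives a connected graph embeddable in $\Sigma$. On the sphere, this construction describes the connected planar graphs with a chosen 3-connected component. There are at most $n$ choices of component, so (\ref{known}) gives
\begin{equation}\label{finite}
\sum_M \frac{\xi^v\eta^\ell}{4\ell}<\infty,
\end{equation}
where $M$ ranges over rooted planar cores. In particular $\xi$ and $\eta$ are finite.

The quadrangulation $Q$ of a core $M$ has a black vertex for each vertex of $M$, a white vertex for each face, and a face for each edge. It is {\em irreducible}: it has no 2-cycles and all its 4-cycles bound faces. By Euler's formula, the mass of $M$ is, up to a constant factor, the product of $\lambda_\bullet=\xi\eta$ over black vertices and $\lambda_\circ=\eta$ over white vertices. We give this mass to all irreducible bipartite quadrangulations. On the sphere they all come from cores.

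The {\em $r$-ball} at a vertex is formed by the faces incident with vertices at distance less than $r$ from it. Balls carry the orientation of $\Sigma$ if it is orientable. Otherwise we ignore orientation.

\begin{lemma}\label{quad}
There are probability distributions $\nu_r$ on finite balls with the following properties. For every $\Sigma$, the rooted irreducible quadrangulations with $j$ vertices have total mass at most $\exp(o(j))$. For every $r$ and $\e>0$, those whose empirical distribution of $r$-balls is further than $\e$ from $\nu_r$, in total variation, have total mass at most $\exp(-\Omega(j))$.
\end{lemma}
\proof A face bounded by a cycle of even length at least 6 can be {\em patched} as follows. Draw a second copy of the cycle inside it, join corresponding vertices, and join a new central vertex to alternate vertices of the copy. All new 4-cycles bound faces.

\smallskip\noindent{\bf The sphere.} The first assertion follows from (\ref{finite}). For the second we use the closure bijection of Fusy, Poulalhon and Schaeffer~\cite{FPS}, which Addario-Berry~\cite{AB} used to find the local limit of 3-connected maps.

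The bijection matches irreducible quadrangular dissections of a hexagon with plane binary trees. Each node of such a tree has three edges or {\em stems} (dangling half-edges), and the nodes are the inner vertices of the dissection. One walks round the tree, and whenever a stem is followed by three sides of edges, one completes the stem to close a quadrangle. The order of these closures is irrelevant. The stems that remain are joined to the hexagon.

Deleting an edge of an irreducible quadrangulation gives such a dissection. Conversely, patching the hexagon gives an irreducible quadrangulation. Hence the trees with $j$ nodes have polynomially bounded mass, and it suffices to study trees.

Let $T_\bullet(z)$ and $T_\circ(z)$ be the mass generating functions of planted trees, by the colour of the first node. For $0<z<1$ they are finite, and
$$T_\bullet=z\lambda_\bullet(1+T_\circ)^2,\qquad T_\circ=z\lambda_\circ(1+T_\bullet)^2 .$$
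These equations bound $T_\bullet$ and $T_\circ$, so both are finite at $z=1$. The normalized mass is then the law $p$ of an almost surely finite two-type branching process, in which each node has two slots that are filled independently. Let $\mu_\bullet$ and $\mu_\circ$ be the mean numbers of children. If $\mu_\bullet\mu_\circ<1$, the total mass in size $j$ is exponentially small and there is nothing to prove. So assume $\mu_\bullet\mu_\circ=1$, and put $\pi_\bullet=1/(1+\mu_\bullet)$ and $\pi_\circ=1-\pi_\bullet$.

Explore the tree depth first. Whether the subtree at a node equals a given tree $t$ is decided in the next $|t|$ steps. Apply Azuma's inequality to the numbers of children, and to these events in each residue class of steps modulo $|t|$. Apart from a set of trees of mass $\exp(-\Omega(j))$, the fraction of nodes with subtree $t$ is within any given tolerance of $\pi_cp(t)$, where $c$ is the colour of the first node of $t$.

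Since $\pi_\circ=\pi_\bullet\mu_\bullet$ and $\pi_\bullet=\pi_\circ\mu_\circ$, the numbers $\pi_cp(t)$ sum to 1 over all trees $t$ with a marked node at any given depth. They define a random infinite tree with a marked node and an infinite line of ancestors, as in Aldous~\cite{Al}. By symmetry, the steps of this line go left or right according to independent fair coins.

It remains to show that, almost surely, each ball in the closure of this tree is finite and is determined by the subtree of some ancestor. Its law is then $\nu_r$. Give heights to the corners along the contour, with a stem raising the height by 2 and a side of an edge lowering it by 1. A closure preserves the heights of the surviving corners. Each corner that it hides is at least as high as the surviving corners just before and just after it.

After all closures within an interval of the contour, the interval consists of a run of sides followed by blocks, each a stem and at most two sides. So a surviving corner is either no higher than all earlier corners of the interval, or at most 2 higher than all later ones.

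Going round a subtree and its parent edge raises the height by 2, just as a stem does. Hence the heights at which the contour reaches successive ancestors form a simple random walk, and the contour leaves each ancestor 4 higher than it arrived. Every corner is therefore preceded and followed by arbitrarily low corners. So it is hidden by closures within the subtree of some ancestor. Once all corners at a node are hidden, the faces at that node are final. This proves the claim.

\smallskip\noindent{\bf Other surfaces.} We use induction on $h$. By the systolic inequality~\cite{Gr,Pu}, $Q$ has a noncontractible cycle of length $O(\sqrt j)$. Its length is at least 6. Cut along it and patch the holes. This gives one or two irreducible quadrangulations of smaller genus. The mass changes by a factor $\exp(O(\sqrt j))$, and the operation can be undone in polynomially many ways. The first assertion follows.

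Suppose that each part with at least $\e'j$ vertices has its distribution of $(r+2)$-balls within $\e'$ of $\nu_{r+2}$. Then all but $O(\e'j)$ vertices have $(r+2)$-balls of bounded size. Only $O(\sqrt j)$ of these have an $r$-ball meeting a patch, and the others have the same $r$-ball as in $Q$. So if $Q$ is exceptional and $\e'$ is small, some part of linear size is exceptional. The second assertion follows. \qed

\section{From 3-connected maps to connected graphs}\label{S4}

In this section $G$ is a uniformly random connected graph on $[n]$ embeddable in $\Sigma$, and $x,x_1,x_2,\dots$ are independent uniform vertices.

For the sphere there is a $\delta_0\in(0,1/2)$ such that, with probability tending to 1, $G$ has a 3-connected component with more than $2\delta_0n$ vertices~\cite{GNR}. A {\em pocket} of a curve system is a complementary region which is an open disc and which, if $\Sigma$ is the sphere, contains at most $(1-\delta_0)n$ vertices of $G$.

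\begin{lemma}\label{pocket}
Fix $k$. The probability that, in some embedding, $x$ lies in a pocket of a curve system of size at most $k$, and that this pocket contains more than $R$ vertices, is $O(R^{-1/2})+o(1)$.
\end{lemma}
\proof By Lemma~\ref{fw} we may assume that the boundary of the pocket meets $G$. Cut along it, and suppose that $j$ vertices lie inside. The inside is drawn in a disc and has a marked vertex. The outside is drawn in $\Sigma$ with one hole. With $e=5h/4-5/2$, Lemma~\ref{count} bounds the probability by a constant times
$$\sum_{j>R}j^{-3/2}\Bigl(\frac{n-j+1}{n}\Bigr)^{e}.$$
The terms with $j\le(1-\delta_0)n$ give $O(R^{-1/2})$. The other terms occur only when $h\ge1$. Then $e\ge-5/4$, and they give $O(n^{-1/4})$. \qed

If $h\ge1$, then Lemma~\ref{fw} and the decomposition of Robertson and Vitray~\cite{RV} show that $G$ is a decorated core with probability tending to 1. For the sphere we use the large component above. In both cases each decoration can be enclosed in a pocket of a curve system of size at most 2. By Lemma~\ref{pocket}, with probability close to 1 most vertices lie in decorations of bounded size. In particular the core $M$ has at least $\delta n$ edges for some small $\delta$.

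Let $Q$ be the quadrangulation of $M$. The {\em anchor} of $x$ is the vertex of $M$ whose decoration contains $x$, or a random end of the edge whose decoration contains $x$. Let $N_r(x)$ be the $r$-ball of $Q$ at the anchor, together with the decorations of its black vertices and faces and the position of $x$, up to isomorphism.

\begin{lemma}\label{local}
For fixed $r$ and $m$, the neighbourhoods $N_r(x_1),\dots,N_r(x_m)$ converge in distribution to independent copies of a finite random neighbourhood.
\end{lemma}
\proof Let ${\bf P}_M$ decorate $M$ independently, with probabilities proportional to mass. By (\ref{known}), the probability that $G$ is a decorated core with a given property is at most
$$n^{O(1)}\sum_M\xi^v\eta^\ell\;{\bf P}_M(\mbox{the property}).$$
We need only cores with between $\delta n$ and $O(n)$ edges. By Lemma~\ref{quad}, we may assume that the balls of $Q$ are distributed almost according to $\nu_{r+2}$.

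Count the vertices of $Q$ that have a given decorated $r$-ball and an $(r+2)$-ball of bounded size. One decoration affects this count by a bounded amount, so the count is exponentially concentrated under ${\bf P}_M$. Hence the empirical distribution of decorated $r$-balls in $Q$ converges in probability. If $Q$ has $j$ vertices, the number of $x$ with $N_r(x)$ of a given kind $\tau$ is thus $(q_\tau+o(1))j$ in probability, for a constant $q_\tau$.

We check that finitely many kinds account for almost all $x$. Most $x$ lie in decorations of bounded size. All but $\e j$ vertices of $M$ have decorated $(r+2)$-balls in a fixed finite set. The exceptional vertices span at most $3\e j+3h$ edges of $M$, and both ends of every other edge have decorated $r$-balls in a fixed finite set. So the check succeeds. It follows that $j/n\to1/\sum q_\tau$, and that the empirical distribution of $N_r(x)$ converges in probability. This implies the lemma. \qed

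Minors are not local, so more is needed.

\begin{defn}[Types]
Given a connected graph with some marked vertices, let $B$ be the subgraph induced by the vertices within distance $r$ of the marks. The {\em $(r,L)$-type} records, up to isomorphism, $B$ with its marks and the $L$-folio of each component of the graph obtained by deleting the edges of $B$. The terminals of a component are its vertices in $B$.
\end{defn}

\begin{lemma}\label{types}
Suppose $5h/4+m-5/2\ge0$, and mark $x_1,\dots,x_m$.
\begin{itemize}
\item[(a)] For all $r\ge1$ and $L$, the $(r,L)$-type of $G$ converges in distribution. If $m=0$, the $L$-folio is full with probability tending to 1.
\item[(b)] For all $L$, $N$ and $\e>0$ there is an $R$ such that the following holds with probability at least $1-\e$, for large $n$. Let $I\subseteq[m]$, and let $B_I$ be induced by the $x_i$ with $i\in I$ and their neighbours. Let $Y$ be any set of at most $N$ vertices at distance more than $R$ from these $x_i$. Then deleting $Y$ does not change the $L$-folio of $G-E(B_I)$ with terminals $V(B_I)$.
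\end{itemize}
\end{lemma}
\proof Throughout we discard events of small probability. ``Bounded'' means bounded in terms of the parameters and of that probability.

\smallskip\noindent{\bf Short curve systems.} Fix any $k$, and consider curve systems $\Gamma$ for $M$ of size at most $k$. The decorations can be drawn so as to avoid $\Gamma$. By Lemma~\ref{pocket}, a pocket containing an anchor has a bounded number of vertices. So an anchor on $\Gamma$ or in a pocket is at bounded distance in $Q$ from $\Gamma$. By Lemma~\ref{local}, the distances between the anchors tend to infinity. Therefore
\begin{equation}\label{one}
\mbox{at most one anchor lies on $\Gamma$ or in a pocket of $\Gamma$.}
\end{equation}
Exactly one region of $\Gamma$ is not a pocket, and its complement lies in a disc. For $h\ge1$ this follows from Lemma~\ref{fw}. For the sphere it follows from (\ref{one}), since $m\ge3$. Call it the {\em main} region.

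\smallskip\noindent{\bf Discs round the marks.} Let $A_i$ consist of the vertices of $M$ within distance $r+2$, in $M$, of the anchor of $x_i$. The ball of radius $r$ about $x_i$ in $G$ lies in the decorations of $A_i$ and of the edges within $A_i$. The faces of $M$ incident with $A_i$ form a 2-connected subgraph of bounded size. The boundary of its main region is a cycle $Z_i$ of $M$ enclosing $A_i$. Pushing $Z_i$ aside gives a simple closed curve round $A_i$ that meets $M$ in a bounded number of vertices and nowhere else.

Among all such curves with $A_i$ in their pocket, choose one with the fewest vertices, say $\kappa_i$. Let $\Delta_i$ be its pocket. Every such curve with at most $\kappa_i+N$ vertices lies, with its pocket, within a bounded distance $R_1$ of the anchor in $Q$. So $\Delta_i$ can be found from $N_{R_1+2}(x_i)$.

Removing the $\Delta_i$ gives a shape $\s^*$, one of boundedly many. Let $M^*$ be the part of $M$ drawn in $\s^*$. Let $O$ be the corresponding part of $G$, with the decorations of the terminals counted as inside the discs.

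\smallskip\noindent{\bf The outside has every minor.} Let $I\subseteq[m]$. Let $Y'$ be a set of at most $N$ vertices of $M$, further than $R_1+2$ in $Q$ from the anchors indexed by $I$. Shrink the holes not in $I$ so that they have no terminals. We claim that $M^*-Y'$ satisfies (W), for any $w$ fixed in advance, and (L).

Given a curve system of size at most $w$, push it off the deleted edges and through the deleted vertices. Then add the boundary of each $\Delta_i$ that it meets. The result is a curve system for $M$ of bounded size. By (\ref{one}), all but at most one of the $\Delta_i$ lie in its main region. So the original system is trivial, which proves (W).

Suppose a curve violates (L) at a hole $i\in I$. Pushing it in the same way gives a curve round $A_i$ with fewer than $\kappa_i+N$ vertices. It lies within distance $R_1$ of the anchor, so it uses no deleted vertex. This contradicts the choice of $\kappa_i$, and the claim is proved.

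By Lemma~\ref{RS}, $M^*-Y'$ has any prescribed graph drawn in its shape as a rooted minor.

\smallskip\noindent{\bf Conclusion.} Take $I=[m]$ and $Y'=\emptyset$. Then the $L$-folio of $O$ is full for $\s^*$, and all terminals lie in one component of $O$. Since $G$ is connected, so is $O$.

The neighbourhoods $N_{R_1+2}(x_i)$ determine the parts of $G$ in the discs and the cyclic orders of the terminals. They also determine $\s^*$: in the orientable case they carry the orientation, and in the nonorientable case any hole can be reversed by a homeomorphism. By (F) they determine the $(r,L)$-type. Now (a) follows from Lemma~\ref{local}.

For (b), take $r=1$. Replace each vertex of $Y$ by its anchor to obtain $Y'$. If $R$ is large enough, $Y'$ is as above and $Y$ avoids the discs $\Delta_i$ with $i\in I$. The part of $G-Y$ outside these discs has $M^*-Y'$ as a rooted minor. So its $L$-folio is full, just as when $Y$ is empty. Apply (F). \qed

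\section{From connected graphs to pieces}\label{S5}

Let $p_\s(n)$ be the number of $\s$-pieces whose set of nonterminals is $[n]$. Let $P$ be one of them, chosen uniformly, with its terminals marked.

\begin{lemma}\label{pieces}
Let $e(\s)\ge0$.
\begin{itemize}
\item[(a)] $p_\s(n)\sim c\,n^{e(\s)-1}\gamma^nn!$ with $c>0$.
\item[(b)] For all $r\ge1$ and $L$, the $(r,L)$-type of $P$ converges in distribution.
\item[(c)] For all $N$ and $\delta,\e>0$ there is an $R$ such that, for large $n$, the following hold with probability at least $1-\e$.
\begin{itemize}
\item[(P1)] Terminals of the same hole are within distance $R$ of each other. Terminals of different holes are not.
\item[(P2)] For every set $Y$ of at most $N$ vertices, $P-Y$ has a component $K$ of genus $h$ with at least $(1-\delta)n$ vertices. Let $I$ be any set of holes whose terminals are further than $R$ from $Y$. Then $K$ contains these terminals and has $H_\s$ as a minor rooted at them.
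\end{itemize}
\end{itemize}
\end{lemma}
\proof Let $\s$ have $k$ terminals, and let $G$ be the random connected graph of Section~\ref{S4} on $n+k+m$ vertices, with $m$ distinct marks. Let $\theta$ be the number of ways to name the neighbours of the marks so that $G$ becomes a capped $\s$-piece, with the marks as caps. Then
$$p_\s(n)=\frac{c_\Sigma(n+k+m)\;{\bf E}\,\theta}{(n+k)(n+k-1)\cdots(n+1)},$$
and the capped version of $P$ is distributed as $G$ biased by $\theta$. By (F), $\theta$ is a bounded function of the $(1,L_\s)$-type. So Lemma~\ref{types}(a) gives (a) and (b), provided that $\lim{\bf E}\,\theta>0$. This is clear when $m=0$.

For $m\ge1$, use the discs $\Delta_i$ of the last proof. Take $r$ so large that, by Lemma~\ref{pocket}, each $\kappa_i$ is at least $k+3$ with probability close to 1. Some fixed choice of the parts inside the discs occurs with probability bounded away from zero for infinitely many $n$. So, for infinitely many $j$, there are $\Omega(j^{e(\s)-1}\gamma^jj!)$ possible graphs $O$ with $j$ nonterminals.

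In each hole of $O$ draw a new $\kappa_i$-cycle, joined by a matching to the old terminals. Declare the required number of its vertices to be the terminals. The result is a $\s$-piece. Each piece arises in a bounded number of ways, because the new cycles have bounded length and their vertices have degree 3. Hence the limit is positive.

For (c), the law of the capped piece has bounded density with respect to that of $G$. So we may discard events of small probability for $G$. The marks are far apart. Since $P$ is connected, each terminal of hole $i$ is joined in $P$ to the cycle $Z_i$ within the disc that $Z_i$ bounds. This disc contains a bounded number of vertices, and the decorated cycle $Z_i$ avoids the cap. This gives (P1).

For (P2), add two more random marks $y$ and $y'$, and apply Lemma~\ref{types}(b) with $N+m$ in place of $N$, $L=L_\s$ and a much smaller $\e$. By Markov's inequality, for most choices of $G$ and the caps its conclusion holds for most pairs $(y,y')$. Also, whatever $Y$ is, few vertices lie within distance $R$ of it, because most balls of radius $2R$ have bounded size.

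So, for every $Y$ and most pairs, we may apply the conclusion to $y$, $y'$ and the caps in $I$, deleting $Y$ and the other caps. By (F), each of the following minors of $P$ then survives in $P-Y$.
\begin{itemize}
\item A path from $y$ to $y'$. This gives a component $K$ containing most vertices.
\item A copy of $H_\s$ with $y$ in a branch set. This shows that $K$ has genus $h$.
\item A copy of $H_\s$ rooted at the terminals of $I$, and a path from one of these terminals to $y$. These give the last assertion. \qed
\end{itemize}

\section{From pieces to gluings}\label{S6}

One graph may be a gluing in many ways. We show that, for reduced schemes, the number of ways is decided near the frame.

\begin{thm}[Gluings]\label{T3}
Let $\cT$ be a finite nonempty set of reduced schemes, all of order $(E,b)$ with $E>0$. Let $t(n)$ be the number of graphs on $[n]$ with three roots that are gluings of pieces along some scheme of $\cT$. Then $t(n)\sim c\,n^{E-1}(\log n)^b\gamma^nn!$ with $c>0$.
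\end{thm}
\proof A {\em decomposition} $D$ consists of a scheme of $\cT$, a labelling of its frame $J$ by elements of $[n]$, and pieces $P_i$ whose nonterminals carry the remaining labels. It determines a rooted graph $G$. By Lemma~\ref{pieces}(a) and (C3), the number of decompositions is
$$d(n)\sim c\,n^{E-1}(\log n)^b\gamma^nn!.$$
It suffices to show that $t(n)/d(n)$ has a positive limit. Choose $D$ uniformly. Let $m_r(D)\ge1$ be the number of decompositions of $G$ whose frame lies within distance $r$ of $J$.

\smallskip\noindent{\bf Step 1: $m_r(D)$ converges in distribution.} Let $B$ be induced by the vertices within distance $r+1$ of $J$. A decomposition counted by $m_r(D)$ is specified by
\begin{itemize}
\item its scheme and the position of its frame in $B$;
\item the piece that receives each component of $G-E(B)$ not in the frame;
\item the terminals that receive each edge of $B$ meeting the frame, and the edges between terminals.
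\end{itemize}
By (F), whether these choices produce pieces is determined by $B$ and the folios of the components of $G-E(B)$. So $m_r(D)$ is a function of the scheme and the $(r+1,L)$-types of the $P_i$, for large $L$. The distribution of the scheme converges. The sizes of the pieces tend to infinity in probability, and given their sizes the pieces are independent and uniform. Apply Lemma~\ref{pieces}(b).

\smallskip\noindent{\bf Step 2: Typical decompositions are close together.} Let $N$ be at least twice the total number of frame vertices and terminals in any scheme of $\cT$. Fix $\e>0$. By (C3) and Lemma~\ref{pieces}(c), there are $\delta\in(0,1)$ and $R$ such that, for large $n$, all but $\e d(n)$ decompositions are {\em typical} in the following sense.
\begin{itemize}
\item Pieces of weight zero have more than $N$ and fewer than $\delta n/2$ vertices.
\item Pieces of positive weight have at least $\delta n$ nonterminals. They satisfy (P1), and they satisfy (P2) with $\delta/4$ in place of $\delta$.
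\end{itemize}
Let $D$ and $D'$ be typical decompositions of the same $G$. We claim that $J'$ lies within distance $r=(N+1)R$ of $J$.

Call two vertices of $J'$ linked if they are adjacent in $J'$ or are images of terminals of one hole. The classes that this relation generates are {\em clusters}. By (P1), a cluster has diameter at most $NR$ in $G$. So if the claim fails, some cluster $C$ is further than $R$ from $J$. It contains no root, since the roots are in $J$.

Let $I$ be the set of holes of $D'$ attached to $C$. If $I$ is empty, then $C$ is a component of $G$ with at most $N$ vertices, disjoint from $J$. But the components disjoint from $J$ are pieces of $D$, and these are larger. So $I$ is nonempty.

Let $P'_j$ be a piece with a hole in $I$. Delete its vertices lying in $J$ and the terminals of its holes outside $I$. By (P1) and (P2), what remains has a component $K'_j$ with at least $3\delta n/4$ vertices. It contains the terminals of $P'_j$ in $I$, and it has $H_{\s'_j}$ as a minor rooted at them.

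The union of $C$ and all these $K'_j$ is connected and avoids $J$. So it lies among the nonterminals of one piece $P_i$ of $D$. This piece is large, so it has positive weight. Delete from $P_i$ its terminals and its vertices in $J'$. By (P2), there remains a component $K$ of genus $h_i$ that omits at most $\delta n/4+N$ vertices of $P_i$.

Thus $K$ meets the nonterminals of every $P'_j$ with a hole in $I$. Since $K$ is connected and avoids $J'$, there is only one such $P'_j$, and it contains $K$. Therefore $h_i\le h'_j$.

On the other hand, $P_i$ has as a minor the graph obtained by gluing $C$ to $H_{\s'_j}$ along the holes in $I$. That graph has genus at most $h_i\le h'_j$. By Lemma~\ref{rigid}, $I$ is a single hole and it is removable. This is a contradiction, and the claim is proved.

\smallskip\noindent{\bf Step 3: Counting.} Put $S(n)=\sum_D1/m_r(D)$. By Step 2, the typical decompositions of one graph contribute at most 1 to $S(n)$. They contribute exactly 1 if the graph has no other decompositions. At most $\e d(n)$ decompositions are not typical, and at most $\e d(n)$ graphs have such a decomposition. Hence
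$$|t(n)-S(n)|\le\e\,d(n).$$
By Step 1, $S(n)/d(n)$ converges. Since $\e$ is arbitrary, $t(n)/d(n)$ converges too.

Finally, take $\e=1/2$. By Step 1 there is a constant $m_0$ such that $m_r(D)\le m_0$ with probability at least $3/4$. Summing over typical $D$ only gives $t(n)\ge d(n)/(4m_0)$. So the limit is positive. \qed

\section{Proof of Theorem~\ref{T1}}\label{S7}

Let $g$ bound the genus in $\cG$. Consider the sphere with three holes, each having one terminal, and the frame consisting of $G_0$ and three isolated roots, with one terminal mapped to each root. This is a reduced scheme of order $(1/2,0)$ belonging to $\cG$.

Any reduced scheme belonging to $\cG$ has $E\le5g/4+1/2$, by Theorem~\ref{T3} and (\ref{known}). It has $b\le g/2$, because genus is additive over components. So a largest order $(E,b)$ exists. Put
$$F(n)=n^{E-1}(\log n)^b\gamma^nn!.$$
We must show that the number $n(n-1)(n-2)|\cG_n|$ of rooted members is asymptotic to $cF(n)$.

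A {\em cutting} of a rooted graph $G$ is an expression of $G$ as a gluing of graphs drawn in shapes of total genus at most $g$, where now negative weights are allowed. Its order is defined as for a scheme. Its {\em complexity} is the total number of frame vertices, terminals and shapes.

Every $G\in\cG$ has a cutting of complexity 7: embed $G$ and make a hole at each root. The order of this cutting is at most $(5g/4+1/2,0)$. Only a bounded number of orders, say $t_0$, are possible below this one.

Take a rapidly increasing sequence $7=K_0<K_1<\cdots$, depending only on $\cG$. Let $o_t$ be the least order of a cutting of $G$ of complexity at most $K_t$. Then $o_t=o_{t+1}$ for some $t\le t_0$. Choose a cutting of order $o_t$ and complexity at most $K_t$. We modify it in three steps. Each operation raises the complexity by an amount bounded in terms of $K_t$, and so is the number of operations. We choose $K_{t+1}$ above all the complexities that can arise. Thus {\em no operation below can lower the order}.

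\smallskip\noindent{\bf Condition (L).} If a graph in a shape of nonnegative weight violates (L), cut along the offending curve. By Lemma~\ref{cut} the curve is trivial, so the part split off has negative weight. The curve meets a vertex, since otherwise a hole would be filled and the order would fall. So the order is unchanged, and the shapes of nonnegative weight have fewer terminals than before. After at most $K_t$ such cuts, (L) holds in all these shapes.

\smallskip\noindent{\bf Condition (W).} For each of these shapes $\s$, let $w$ be the number given by Lemma~\ref{RS} for $H_\s^+$. A nontrivial curve system of size at most $w$ would lower the order, by Lemma~\ref{cut}. So (W) holds, and $H_\s^+$ is a rooted minor.

The component containing this minor is a $\s$-piece. Since it has genus $h$, all other components are planar, and they have no terminals. Move them to a new sphere without holes.

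Now absorb everything of negative weight into the frame. This exhibits $G$ as a gluing of pieces along a scheme. The scheme belongs to $\cG$, because $G\in\cG$.

\smallskip\noindent{\bf The scheme is reduced.} Suppose a hole is removable, and let $C$ be the part of the enlarged frame attached to it. Draw $C$ in the hole and contract the pendant edges. Delete $C$ from the old frame and from the graphs of negative weight. This gives a cutting of no greater complexity in which one nonnegative weight has fallen by 1. The order is then lower, which is impossible.

\smallskip
So every rooted $G\in\cG$ has a cutting of complexity at most $K=K_{t_0+1}$ that yields a reduced scheme belonging to $\cG$. Its order is at most $(E,b)$.

By Lemma~\ref{count}, (C1) and (C2), the graphs for which the order is smaller than $(E,b)$ number $o(F(n))$. Those for which it equals $(E,b)$, but the enlarged frame has more than $N\ge2K$ vertices, number $O(N^{-1/4}F(n))$.

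Let $\cT_N$ be the set of reduced schemes of order $(E,b)$ belonging to $\cG$ with at most $N$ frame vertices and at most $N$ terminals. Up to isomorphism it is finite, and it is nonempty for large $N$. All remaining graphs are gluings of pieces along schemes of $\cT_N$, and all such gluings are in $\cG$. By Theorem~\ref{T3} they number asymptotically $c_NF(n)$ with $c_N>0$. Hence
$$c_N-o(1)\;\le\;\frac{n(n-1)(n-2)\,|\cG_n|}{F(n)}\;\le\;c_N+O(N^{-1/4})+o(1).$$
The $c_N$ are nondecreasing, and these inequalities show that they are bounded. Letting $N\to\infty$ completes the proof. \qed

\section{Proof of Theorem~\ref{T2}}\label{S8}

The graphs in $\Sigma$ with no $H$ minor form a minor-closed class containing the planar graphs, so Theorem~\ref{T1} applies. By Lemma~\ref{RS}, all their embeddings in $\Sigma$ have bounded face-width. By Lemma~\ref{fw}, the probability in (i) is therefore $O(n^{-1/2})$ in the orientable case and $O(n^{-1/4})$ otherwise. This proves (i) and the upper bounds in (ii).

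For the lower bounds, let $H$ have an embedding of face-width at least $w_\Sigma$. By uniqueness, no graph with an embedding in $\Sigma$ of face-width at most 2 has an $H$ minor. We give two schemes, each with one shape and with one hole for each root.
\begin{itemize}
\item If $\Sigma$ is orientable, take the orientable surface of Euler genus $h-2$. Add two more holes with one terminal each, joined by an edge of the frame.
\item If $\Sigma$ is nonorientable, take a surface of genus $h-1$. Add one more hole with terminals $t_1,t_2,t_3,t_4$ in this order, and frame edges $t_1t_3$ and $t_2t_4$.
\end{itemize}
Both schemes are reduced. Their gluings embed in $\Sigma$ with face-width at most 2, by sending the frame edges through a handle or a crosscap. Their weights are $5h/4$ and $5h/4+1/4$, while the scheme for all graphs on $\Sigma$ has weight $5h/4+1/2$. The differences are $1/2$ and $1/4$, which proves (ii).

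The classes in (iii) are defined by finitely many minors. Adding planar components changes neither genus, so these classes are tame.

For (iv), a 3-connected toroidal graph of large face-width does not embed in the Klein bottle. So (ii) bounds the first class by $O(n^{-3/2}\gamma^nn!)$. The first scheme above, with $h=2$, belongs to this class and attains the bound.

The second class is minor-closed, and (\ref{known}) and (C2) bound it by $O(n^{-1}(\log n)^{k-1}\gamma^nn!)$. The scheme with $k$ tori, one of which has three holes for the roots, has order $(3,k-1)$ and attains the bound. \qed

\section{Remarks on Other Minor-Closed Classes}\label{S9}

Theorem~\ref{T1} does not settle the problem for all minor-closed classes, and each of its two main hypotheses marks a real change of behaviour.
\begin{itemize}
\item If a minor-closed class of bounded genus omits a planar graph, its growth rate is smaller than $\gamma$, by the results of~\cite{McD} on appearances of planar subgraphs. Factors such as $\exp(c\sqrt n)$ then occur~\cite{BW}. So the theorem covers exactly the minor-closed classes of bounded genus that have the planar growth rate.
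\item If the genus is unbounded, the number of nonplanar parts need not be bounded, and apex vertices and vortices can appear. Our cutting argument does not handle these.
\item The constant $c$ is obtained as a limit. Unlike the constants in~\cite{BG}, it comes with no explicit formula.
\end{itemize}

\end{document}
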